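\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\TP}{\operatorname{TP}}
\newcommand{\dquot}{/\hspace{-3pt}/}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\gl}{\mathfrak{g}}

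\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Integral K-theory of Hamiltonian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hamiltonian fibrations over the two-sphere split in every complex oriented cohomology theory, but over other bases torsion can obstruct splitting. We show that all Hamiltonian fibrations over a connected finite complex $B$ split in integral complex K-theory if and only if $H^3(B;\ZZ)$ is torsion-free. Over an arbitrary connected finite complex, the K-theory of the fiber is generated by classes on the total space that are twisted by the Brauer group of the base.

The proof uses classifying spaces for families of bundles over circles and chains of spheres. Holomorphic curves carry K-theory classes from one end of a chain to the other, and the nil-invariance of $K(1)$-local algebraic K-theory shows that there are enough chains.
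\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
A \emph{Hamiltonian fibration} is a fiber bundle
$$M\to P\xrightarrow{\pi} B$$
whose fiber is a closed connected symplectic manifold and whose structure group is the group $\Ham(M)$ of Hamiltonian diffeomorphisms. Examples come from Hamiltonian actions of compact connected Lie groups and from smooth projective families over simply connected varieties. In these examples, $P$ has the rational cohomology groups of $B\times M$. Lalonde and McDuff \cite{LM} asked whether Hamiltonian fibrations always split in this way. Building on the case $B=S^2$ \cite{LMP,McDuff}, they proved it for several classes of bases, including spheres, coadjoint orbits and complexes of dimension at most three.

This paper is about the integral form of the problem: \emph{over which bases does every Hamiltonian fibration split, torsion included?} Abouzaid, McLean and Smith \cite{AMS1} proved splitting over $S^2$ in every complex oriented cohomology theory, and Bai and Pomerleano \cite{BP} extended this to products of Grassmannians. Bai, Pomerleano and Xu \cite{BPX} proved splitting with coefficients in any field over smooth projective stably rational varieties, and they asked whether it holds there for complex oriented theories. All of these results depend on the presence of holomorphic spheres in the base.

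We solve the problem for complex K-theory. Call $\pi$ \emph{K-split} if there is an isomorphism of $K^*(B)$-modules
$$K^*(B\times M)\cong K^*(P)$$
that commutes with restriction to the fiber.

\begin{theorem} \label{thm:main}
Let $B$ be a connected finite CW-complex. Every Hamiltonian fibration over $B$ is K-split if and only if $H^3(B;\ZZ)$ is torsion-free.
\end{theorem}

There is no hypothesis on the fiber, and $B$ may have arbitrary torsion in other degrees. The theorem applies, for instance, to tori, to simply connected closed four-manifolds and to all $2$-connected finite complexes. We prove it one prime at a time.

\begin{theorem} \label{thm:local}
Let $p$ be a prime and let $B$ be a connected finite CW-complex such that $H^3(B;\ZZ)$ has no $p$-torsion. For every Hamiltonian fibration over $B$, the restriction map $K^0(P)_{(p)}\to K^0(M)_{(p)}$ is surjective.
\end{theorem}

The proof of Theorem \ref{thm:local} occupies \S\S2--4. Here we draw the consequences.

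\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $H^3(B;\ZZ)$ is torsion-free. Apply Theorem \ref{thm:local}, for all $p$, to the Hamiltonian fibration $P\times M\to B$. It shows that the class of the diagonal in $K^0(M\times M)$ extends to a class $\Delta\in K^0(P\times M)$. Consider
$$K^*(B\times M)\xrightarrow{(\pi\times 1)^*} K^*(P\times M)\xrightarrow{\cdot\Delta} K^*(P\times M)\to K^*(P),$$
where the last map is integration over the almost complex manifold $M$. The composite is $K^*(B)$-linear and is natural for restriction to subspaces of $B$. Over the base point it is the identity. It is therefore an isomorphism over every point, and hence over $B$ by induction on the cells.

Conversely, let $0\ne\tau\in H^3(B;\ZZ)$ be a torsion class. By a theorem of Serre \cite{Grothendieck}, $\tau$ is the Dixmier--Douady class of a $PU(N)$-bundle for some $N$. The associated $\CP^{N-1}$-bundle is Hamiltonian, and a generator of $H^2(\CP^{N-1};\ZZ)$ transgresses to $\tau$. Taking first Chern classes, we see that the class of the hyperplane bundle does not extend to the total space.
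\end{proof}

The torsion subgroup $\operatorname{Br}(B)$ of $H^3(B;\ZZ)$ is the topological Brauer group. It accounts for the failure of splitting in general. Note that a twist pulled back from $B$ is trivial on the fiber.

\begin{corollary} \label{cor:twisted}
For every Hamiltonian fibration over a connected finite CW-complex $B$, the restriction map from twisted K-theory
$$\bigoplus_{\tau\in \operatorname{Br}(B)} K^*_{\pi^*\tau}(P)\to K^*(M)$$
is surjective.
\end{corollary}

\begin{proof}
Since $\Ham(M)$ is connected, the fibration extends over any $2$-cells attached to $B$, so we may assume that $B$ is simply connected. Let $B'\to B$ be a fiber product of projective bundles whose Dixmier--Douady classes generate $\operatorname{Br}(B)$. The Serre spectral sequence gives $H^3(B';\ZZ)\cong H^3(B;\ZZ)/\operatorname{Br}(B)$. Hence $K^*(B'\times_B P)\to K^*(M)$ is surjective by Theorem \ref{thm:main}. By the projective bundle formula, every class on $B'\times_B P$ is a sum of products of twisted classes on $P$ with twisted line bundles on $B'$. These line bundles are trivial on $M$.
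\end{proof}

\begin{corollary} \label{cor:projective}
Let $B$ be a simply connected smooth complex quasi-projective variety such that $H^3(B;\ZZ)$ is torsion-free. Every smooth projective morphism $P\to B$ with connected fibers is K-split.
\end{corollary}

\begin{proof}
A relatively ample line bundle makes $P\to B$ a symplectic bundle whose symplectic class extends to $P$. Over a simply connected base, such a bundle is Hamiltonian \cite[Theorem 1.1]{LM}.
\end{proof}

\begin{remark}
Smooth projective stably rational varieties are simply connected and have torsion-free $H^3$ \cite{AM}. Thus, Theorem \ref{thm:main} answers the question at the end of \cite[\S1.2]{BPX} in the case of K-theory. It also shows that K-splitting yields no obstruction to stable rationality beyond that of Artin and Mumford.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} is false for integral cohomology and for complex cobordism. The space $BG_2$ is $3$-connected and has $2$-torsion in its cohomology \cite{Borel}. By the Leray--Hirsch theorem, $H^*(BT;\ZZ)\to H^*(G_2/T;\ZZ)$ cannot be surjective, where $T$ is a maximal torus. Hence, over a large skeleton of $BG_2$, the universal $G_2/T$-bundle splits in neither theory.

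That K-theory behaves better is known for Lie groups. Harada and Landweber \cite{HL} proved that $K_G^*(M)\to K^*(M)$ is surjective for a compact Hamiltonian $G$-manifold, if $G$ is compact and connected and $\pi_1(G)$ is torsion-free. Theorem \ref{thm:main} is a counterpart for the whole group $\Ham(M)$.
\end{remark}

\begin{remark}
For a given $B$, the hypothesis of Theorem \ref{thm:local} excludes only finitely many primes. Applying the theorem to $P\times M$ and taking Chern characters therefore gives the rational splitting asked for in \cite{LM}. The previous remark shows that the integral statement is not a formal consequence of the rational one.
\end{remark}

Our starting point is Berglund's work on families of bundles \cite{Berglund}. Families of $G$-bundles over a space $X$, with holonomy in a monoid $\mathcal{H}$, are classified by $\map(X,BG)\dquot \mathcal{H}$, and the total bundle is classified by the evaluation map \cite[\S\S2.3--2.4]{Berglund}. For an odd sphere $X$, his rational model of this space is a de Rham complex whose differential has been multiplied by the Euler class \cite[\S4.2]{Berglund}. The Poincar\'e lemma then forces the Euler class to annihilate the tautological classes. For the circle, this phenomenon goes back to Goodwillie \cite{Goodwillie}.

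We take $G=\Ham(M)$, replace $BG$ by $B$, and let $X$ be a circle or a chain of spheres. In a family of Hamiltonian bundles over chains, holomorphic curves carry a splitting from one end to the other (\S4). No symplectic structure on $B$ is involved. What has to be shown is that there are enough families of chains with one end at the base point. Removing a disc around the other end gives a fibration over $\map(S^1,B)\dquot S^1$ (\S2), to which we apply a K-theoretic form of the vanishing above (\S3). The Poincar\'e lemma requires denominators, and in its place we use a theorem of Bhatt, Clausen and Mathew on $K(1)$-local algebraic K-theory \cite{BCM}. The analysis of holomorphic curves is quoted from the work of Abouzaid, McLean and Smith.

\section{Families of bundles over chains of spheres}
In this section, $B$ is a simply connected finite CW-complex with base point $*$. We construct a classifying space for families of chains of spheres in $B$, and we record the one property of it that will be needed in \S3.

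\subsection{Local systems}
Spaces, spectra and modules are treated $\infty$-categorically. A \emph{local system} on a space $S$ is a functor $V$ from $S$ to $KU$-modules. It is \emph{constant} if it is equivalent to a constant functor. It has \emph{exponent $p^r$} if $p^r$ times the identity of each fiber is null. We write $H^*(S,S';V)$ for the homotopy groups, graded cohomologically, of the spectrum of sections of $V$ relative to $S'$.

Suppose that $S$ is connected and pointed, and let $V_0$ be the fiber at the base point. A map of local systems on $S$ is an equivalence if it is one at the base point. Hence $V$ is constant if and only if the identity of $V_0$ extends to a section of $\Hom_{KU}(V_0,V)$.

Let $\PP=\CP^\infty=BS^1$. Its points are Hermitian lines $\ell$, with unit circles $S(\ell)$, and its base point is denoted $\CC$. For a space $F$, put $LF=\map(S^1,F)$ and
$$\cL F=LF\dquot S^1.$$
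We realize $\cL F$ as the space of pairs $(\ell,\gamma\colon S(\ell)\to F)$. The constant loops form a subspace $F\times\PP$. If $F$ is simply connected, then $\cL F$ is connected and has fundamental group $\pi_2(F)$.

\subsection{Chains of spheres}
We use the expanded degenerations of Li \cite{Li}. Let $S_n$ be the space of tuples
$$s=(\ell_0,\ldots,\ell_n;t_1,\ldots,t_n),\qquad \ell_i\in\PP,\quad t_i\in\Hom(\ell_i,\ell_{i-1}).$$
Write the points of the sphere $\ell_i\cup\{\infty\}$ as $w_i=[a_i:b_i]$, with $a_i\in \ell_i$ and $b_i\in\CC$. Define $\cC_n\to S_n$ to have fibers
$$C_s=\{(w_0,\ldots,w_n)\mid b_ia_{i-1}=b_{i-1}t_i(a_i)\text{ for } 1\le i\le n\}.$$
Thus, $w_{i-1}=t_i(w_i)$ wherever this makes sense. The curve $C_s$ is a chain of spheres with one node for each $t_i$ that vanishes. Where all $t_i\neq0$, the family is a $\CP^1$-bundle. Its two ends are the sections
$$\sigma_0=(0,\ldots,0),\qquad \sigma_\infty=(\infty,\ldots,\infty).$$

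If we require $\ell_i\in\CP^N$ for all $i$, we obtain a proper morphism $\cC_n^N\to S_n^N$ of smooth quasi-projective varieties. Indeed, the open sets $\{w_n\ne\infty\}$ and $\{w_0\neq0\}$ are the total spaces of the line bundles $\ell_n$ and $\ell_0^*$. The rest is covered by the sets $\{w_{i-1}\ne\infty,\ w_i\ne0\}$, on which $w_{i-1}$, $1/w_i$ and the parameters other than $t_i$ are free coordinates.

Let $\cD_n\subset\cC_n$ be the complement of the open disc bundle $\{|w_n|<1\}$. It is a family of nodal discs with boundary $S(\ell_n)$.

\subsection{The universal family}
\begin{definition}
Let $Y_n$ be the simplicial set whose $k$-simplices are pairs of continuous maps
$$s\colon\Delta^k\to S_n,\qquad f\colon s^*\cD_n\to B,$$
such that $f\sigma_\infty=*$. Appending $\ell_{n+1}=\ell_n$ and $t_{n+1}=\mathrm{id}$ to $s$ does not change the family of discs, so it defines an inclusion $Y_n\subset Y_{n+1}$. Put $Y=\bigcup_nY_n$.
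\end{definition}

We do not distinguish between a space and its singular complex. Restriction to the boundary defines a map $Y\to\cL B$.

\begin{lemma}
The maps $Y_n\to\cL B$, and hence $Y\to\cL B$, are Kan fibrations.
\end{lemma}

\begin{proof}
Let $(s,f)$ be a family over a disc $Z$, and let $(\ell(z,\lambda),\gamma(z,\lambda))$, for $\lambda\in I$, be a homotopy of its boundary. We must lift the homotopy. Choose a continuous family of isometries $\phi_{z,\lambda}\colon\ell(z,\lambda)\to\ell_n(z)$ with $\phi_{z,0}=\mathrm{id}$. Replace $\ell_n$ by $\ell(z,\lambda)$ and $t_n$ by $t_n\phi_{z,\lambda}$. The resulting family of discs is isomorphic to $s^*\cD_n\times I$. Using the collar $1\le|w_n|\le2$, we extend $f$ and $\gamma$ over it by a homotopy that is stationary outside the collar.
\end{proof}

Let $Y^c\to B\times\PP$ be the restriction of $Y$ to the constant loops. For a simplex of $Y^c$, the map $f$ extends over the closed chains by a map that is constant on each disc $\{|w_n|\le1\}$. The projection $Y^c\to B$ is then evaluation at $\sigma_0$. The constant maps in $Y_0$ define a section
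$$e\colon \PP\to Y^c$$
over $\{*\}\times\PP$, and $\ell_0\colon Y^c\to\PP$ is a left inverse of $e$. We put $y_0=e(\CC)$.

The next result is the reason for allowing nodes. It is an instance of the principle that nodal annuli trivialize the rotation action, cf.~\cite{DC}.

\begin{proposition} \label{prop:nodes}
Let $V$ be the local system on $\cL B$ obtained by applying $KU/p^r\wedge(-)_+$ to the fibers of $Y$. If $\alpha\colon S^2\to B$ represents an element of $p^r\pi_2(B)$, then the pullback of $V$ to $S^2\times\PP$ is constant.
\end{proposition}

\begin{proof}
We have $V=\operatorname{colim}V_n$, where $V_n$ is defined using $Y_n$. Let $X_n$ be the restriction of $Y_n$ to $B\times\{\CC\}$. There is a map over $B\times\PP$,
$$j\colon X_n\times\PP\to Y^c,$$
which appends $\ell_{n+1}=\ell$ and $t_{n+1}=0$ to $s$ and composes $f$ with the projection that forgets $w_{n+1}$. For $\ell=\CC$, we may instead append $t_{n+1}=\lambda\cdot \mathrm{id}$ with $0\le\lambda\le1$, because $|w_{n+1}|\le1$ then implies $|w_n|\le1$. This is a homotopy over $B$ from $j(-,\CC)$ to the inclusion. Consequently, the map $V_n|_B\to V|_B$ extends to a map
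\begin{equation} \label{eq:extension}
\mathrm{pr}_B^*(V_n|_B)\to V|_{B\times\PP}.
\end{equation}

The system $V$ has exponent $p^r$. Its pullback to $S^2$ is classified by an element of $p^r\pi_1\End_{KU}(V_*)=0$, where $V_*$ is the fiber at the base point, so it is constant. An abelian group of bounded exponent is a direct sum of cyclic groups. Hence $V_*\simeq\bigoplus_iC_i$, where each $C_i$ is a shift of some $KU/p^k$. A trivialization over $S^2$ gives maps $C_i\to\alpha^*V$. Since $C_i$ is compact and $S^2$ is finite, each of them factors through some $\alpha^*V_n$, and so extends over $S^2\times\PP$ by \eqref{eq:extension}. The sum of these extensions is an equivalence at the base point.
\end{proof}

\subsection{Holomorphic families}
Finite parts of the universal family embed in holomorphic families. The map to $B$ remains merely continuous.

\begin{lemma} \label{lemma:thicken}
Let $Z\subset Y^c$ be a finite simplicial subset that contains $y_0$. There is a proper holomorphic map of K\"ahler manifolds $\cC\to U$ with holomorphic sections $\sigma_0,\sigma_\infty$, a continuous map $f\colon\cC\to B$ and an embedding $|Z|\subset U$, such that
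\begin{enumerate}
\item $f\sigma_\infty$ is constant, and $f\sigma_0$ restricts to the projection $|Z|\to B$,
\item the family is a $\CP^1$-bundle near $y_0$, and $f$ is constant on the fiber over $y_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $n$ and $N$, the simplices of $Z$ assemble to maps $s\colon|Z|\to S_n^N$ and $f\colon s^*\cC_n^N\to B$. Embed $|Z|$ in some $\CC^m$ and identify it with the graph of $s$ in $S'=\CC^m\times S_n^N$. Put $\cC'=\CC^m\times\cC_n^N$. Extend $f$ to the closed set $\cC'|_{|Z|}\cup\sigma_\infty(S')$ by the constant map $*$. Since $B$ is an absolute neighborhood retract, $f$ extends to an open neighborhood of this set. By properness, the neighborhood contains $\cC'|_U$ for some open $U\supset|Z|$.
\end{proof}

\section{K-theory of free loop spaces}
Fix a prime $p$. The goal of this section is Theorem \ref{thm:constant}, which says that a local system as in Proposition \ref{prop:nodes} becomes constant on $B$ after a change of coefficients. We write $L_{K(1)}$ for localization with respect to mod $p$ K-theory. On modules over connective K-theory $ku$, it inverts the Bott element and completes at $p$.

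\subsection{A change of coefficients}
\begin{definition}
For a $KU$-module $N$ with an action of $S^1$, i.e., a local system on $\PP$, put
$$\sT(N)=L_{K(1)}\big((\THH(\ZZ)\wedge\tau_{\ge0}N)^{hS^1}\big),$$
where $S^1$ acts diagonally.
\end{definition}

The functor $\sT$ is additive and lax symmetric monoidal, and it takes values in $KU$-modules. If the action on $N$ is trivial, there is a natural map $\tau_{\ge0}N\to\sT(N)$. Applied pointwise, $\sT$ turns local systems on $S\times\PP$ into local systems on $S$. For a local system $V$ on $\cL B$, we write $\sT(V)$ for the local system $\sT(V|_{B\times\PP})$ on $B$.

\begin{lemma} \label{lemma:faithful}
There is a map of $KU$-algebras $\sT(KU)\to\WW$, where $\pi_1\WW=0$ and $\pi_0\WW$ is faithfully flat over $\ZZ_{(p)}$.
\end{lemma}

\begin{proof}
Let $\cO$ be the ring of integers of $\CC_p$ and let $\cO^\flat$ be its tilt, a perfect domain of characteristic $p$. We use the following results, see \cite{Suslin,Hesselholt,BMS} and the summary in \cite{BCM}.
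\begin{itemize}
\item $K(\cO;\ZZ_p)$ is equivalent to $ku_p^\wedge$ as a commutative ring spectrum.
\item $\pi_*\TP(\cO;\ZZ_p)=W(\cO^\flat)[\sigma^{\pm1}]$, where $|\sigma|=2$.
\item The trace sends the Bott element to a unit multiple of $([\epsilon]-1)\sigma$, where $\epsilon\in\cO^\flat$ and $\epsilon\neq1$.
\end{itemize}
The trace is an $S^1$-equivariant map of commutative ring spectra $ku\to\THH(\cO;\ZZ_p)$, for the trivial action on $ku$. It extends to $\THH(\ZZ)\wedge ku$, and so induces a map from $\sT(KU)$ to $\WW=L_{K(1)}\TP(\cO;\ZZ_p)$. By the results above, $\WW$ is even, and $\pi_0\WW$ is the $p$-completion of $W(\cO^\flat)[([\epsilon]-1)^{-1}]$. This ring is torsion-free, and it is non-zero modulo $p$.
\end{proof}

\subsection{Descent to the second Postnikov section}
For a space $F$, let $K(F;\ZZ)$ be the algebraic K-theory of the category of compact objects among the functors from $F$ to $H\ZZ$-modules. If $F$ is connected, this is the K-theory of the ring spectrum $\ZZ[\Omega F]=H\ZZ\wedge\Omega F_+$. The topological Hochschild homology of this category is $\THH(\ZZ)\wedge LF_+$ with the diagonal action, and the trace is a lax symmetric monoidal natural transformation
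\begin{equation} \label{eq:trace}
K(F;\ZZ)\to(\THH(\ZZ)\wedge LF_+)^{hS^1},
\end{equation}
see \cite{BGT} and \cite[\S IV.3]{NS}. Put $\sK(F)=L_{K(1)}K(F;\ZZ)$.

\begin{theorem}[\cite{BCM}, see also \cite{LMMT}] \label{thm:truncating}
For every connected space $F$, the map $\sK(F)\to\sK(B\pi_1F)$ is an equivalence.
\end{theorem}

\begin{proof}
By \cite[Theorem 1.1]{BCM}, $L_{K(1)}K(A)\to L_{K(1)}K(A[1/p])$ is an equivalence for every associative $H\ZZ$-algebra $A$. If $A$ is connective and $p$ is invertible in $A$, then the fiber of $BGL(A)\to BGL(\pi_0A)$ is simply connected and has uniquely $p$-divisible homotopy groups. Hence $K(A)\to K(\pi_0A)$ is a mod $p$ equivalence on connective covers. Apply this to $A=\ZZ[\Omega F][1/p]$.
\end{proof}

For a pointed simply connected space $B$, let $\rho\colon B\to\overline B=K(\pi_2B,2)$ be its second Postnikov section.

\begin{proposition} \label{prop:descent}
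There is a functor $\sD_B$ from local systems on $\cL B$ to local systems on $\overline B$, with natural equivalences
$$\rho^*\sD_B(V)\simeq\sT(V),\qquad \sD_{B'}\big((\cL g)^*V\big)\simeq\overline g^{\,*}\sD_B(V),$$
the latter for every pointed map $g\colon B'\to B$ of simply connected spaces.
\end{proposition}

\begin{proof}
Write $\Sph[F]=\Sigma^\infty F_+$ and $KU[F]=KU\wedge F_+$. The assembly map, the trace \eqref{eq:trace} and the map $\Sph[LF]\to\tau_{\ge0}KU[LF]$ give lax symmetric monoidal transformations
\begin{equation} \label{eq:chain}
\Sph[F]\to\sK(F)\to\sT(KU[LF]).
\end{equation}
The functor $\Sph[-]$ is the unit for Day convolution, so it admits an essentially unique such transformation to any lax symmetric monoidal functor. In particular, the composite \eqref{eq:chain} is the map induced by the inclusion of the constant loops.

Let $H=\Omega B$ and $\overline H=\Omega\overline B$. These are connected groups, and $\overline H=B\pi_1H$. For $F=H$ or $F=\overline H$, the maps \eqref{eq:chain} are maps of ring spectra. By Theorem \ref{thm:truncating}, we obtain a ring map
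\begin{equation} \label{eq:ring map}
\Sph[\overline H]\to\sK(\overline H)\simeq\sK(H)\to\sT(KU[LH]).
\end{equation}
It is natural in $B$. By naturality of assembly, its restriction to $\Sph[H]$ is induced by the constant loops.

The space $LB$ is connected, its base point is fixed by $S^1$, and its loop group is $LH$. A local system $V$ on $\cL B$ is therefore the same thing as an $S^1$-equivariant $KU[LH]$-module $V_0$. Then $\sT(V_0)$ is a module over the $KU$-algebra $\sT(KU[LH])$. Restriction along \eqref{eq:ring map} makes it a $KU[\overline H]$-module, and we let $\sD_B(V)$ be the corresponding local system on $\overline B$. Restricting further to $H$ recovers the action by constant loops, which is the first equivalence. The second follows from the naturality of \eqref{eq:ring map}.
\end{proof}

If $B$ is $2$-connected, this already shows that $\sT(V)$ is constant. The next two subsections deal with $\pi_2(B)$.

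\subsection{Classifying spaces of tori}
For a $KU$-module $R$, we have $R^*(\PP)=R^*[[u]]$, and the character of weight $m$ has Euler class $[m](u)=(1+u)^m-1$.

\begin{lemma} \label{lemma:series}
Let $A$ be an abelian group with $p^rA=0$.
\begin{enumerate}
\item For $m\neq0$, multiplication by $[m](u)$ is injective on $A[[u]]$.
\item An element of $A[[u]]$ that is divisible by $[p^k](u)$ for all large $k$ is zero.
\item If $o\in A[[x_1,\ldots,x_n]]$ and $o([m_1](u),\ldots,[m_n](u))=0$ for all $m_i\in p^r\ZZ$, then $o=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) holds because $[p^k](u)$ tends to zero $u$-adically in $\ZZ/p^r[[u]]$. For (1) and (3),filter $A$ by the subgroups $p^iA$ and apply linear functionals to the quotients. This reduces us to $A=\mathbb{F}_p$, where (1) is clear. For (3), take $m_i=p^{ki}$, so that $[m_i](u)=u^{m_i}$. If $o\neq 0$, consider its least monomial in the lexicographic order in which $x_n$ is most significant. For large $k$, the image of this monomial has smaller degree than the image of any other.
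\end{proof}

\begin{lemma} \label{lemma:torus}
Let $T$ be a torus and let $N$ be a local system of exponent $p^r$ on $BT$. If the pullback of $N$ along $B\alpha\colon BS^1\to BT$ is constant for every $\alpha\in p^r\Hom(S^1,T)$, then $N$ is constant.
\end{lemma}

\begin{proof}
Write $T=T'\times S^1$. By induction on the rank, $N$ is constant on $BT'$. Put $\mathcal{N}=\Hom_{KU}(N_0,N)$, $R=\End_{KU}(N_0)$ and $F_j=BT'\times\CP^j$. It suffices to extend any section $\sigma$ of $\mathcal{N}$ from $F_{j-1}$ to $F_j$, for $j\geq 1$. The obstruction is a class
$$o\in H^1(F_j,F_{j-1};\mathcal{N})\cong R^{1-2j}(BT').$$

Take $\alpha=(\beta,m)$ with $\beta\in p^r\Hom(S^1,T')$ and $m=p^k$, where $k\ge r$. The homotopy pullback of $F_{j-1}\to BT$ along $B\alpha$ is $S^{2j-1}\dquot S^1$, where the circle acts with weight $m$. By Lemma \ref{lemma:series}(1) and the Gysin sequence,
$$R^*(BS^1)\to R^*(S^{2j-1}\dquot S^1)$$
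is surjective. Since $\mathcal{N}$ is constant on $BS^1$, the pullback of $\sigma$ extends over all of $BS^1$. Hence the pullback of $o$ vanishes.

The homotopy pullback of $BT'\simeq F_j\setminus F_{j-1}$ is $BC_m$, where $C_m\subset S^1$ is cyclic of order $m$, and it maps to $BT'$ via $\beta$. Thus, $\beta^*o\in R^*[[u]]$ vanishes in $R^*(BC_m)=R^*[[u]]/[m](u)$. As $k\ge r$ is arbitrary, $\beta^*o=0$ by Lemma \ref{lemma:series}(2). As $\beta$ is arbitrary, $o=0$ by Lemma \ref{lemma:series}(3).
\end{proof}

\subsection{The two-sphere}
Write $S^2=SU(2)/T_1$, where $T_1$ is the diagonal torus. The space $LSU(2)/T_1$ is simply connected, and it fibers over $LS^2$ with fiber $LT_1/T_1\simeq\ZZ$. The polynomial loops form a weakly equivalent subspace $X$, the affine flag variety. It follows that
$$c\colon X\dquot S^1\to\cL S^2$$
is a model for the universal cover.

We recall the Bruhat decomposition, see \cite[Chapter 8]{PS} and \cite{HHH}. The space $X$ has an exhaustive filtration by closed subspaces $X_j$, starting with the base point, that are stable under rotation and under the Borel subgroup of $SL_2(\CC)$. Each $X_j$ is obtained from $X_{j-1}$ by equivariantly attaching the disc $D(W_j)$ of a complex representation $W_j$ of $S^1$.

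A coset $\gamma T_1$ is fixed by rotation exactly when $\gamma(z)=g\cdot\operatorname{diag}(z^m,z^{-m})$ for some $g\in SU(2)$ and $m\in\ZZ$. Thus, $X^{S^1}$ is a disjoint union of spheres, each of which maps homeomorphically onto the constant loops in $LS^2$. The intersection of $X_j$ with one of these spheres is closed and stable under the Borel subgroup. It is therefore empty, a point, or the whole sphere.

\begin{proposition} \label{prop:sphere}
Let $V$ be a local system of exponent $p^r$ on $\cL S^2$ that is constant on $S^2\times\PP$. Then $\sD_{S^2}(V)$ is constant.
\end{proposition}

\begin{proof}
We first show that $c^*V$ is constant, by a variant of the injectivity argument of \cite{HHH}. Put $\mathcal{N}=\Hom_{KU}(V_0,c^*V)$ and $R=\End_{KU}(V_0)$. By hypothesis, $\mathcal{N}$ is constant on $X^{S^1}\times\PP$, and hence on each $D(W_j)\dquot S^1$. The obstruction to extending a section from $X_{j-1}\dquot S^1$ to $X_j\dquot S^1$ therefore lies in the source of the restriction map in Borel cohomology
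$$R^1_{S^1}\big(D(W_j),S(W_j)\big)\to R^1_{S^1}\big(D(W_j^{S^1}),S(W_j^{S^1})\big).$$
This map is multiplication by the Euler class of $W_j/W_j^{S^1}$, so it is injective by Lemma \ref{lemma:series}(1). The image of the obstruction is the obstruction to extending the section from $X_{j-1}^{S^1}\times\PP$ to $X_j^{S^1}\times\PP$. It vanishes, because the coefficients there are constant, and each component of $X_j^{S^1}$ either misses $X_{j-1}$ or retracts onto its intersection with $X_{j-1}$. Thus, all sections extend, and $c^*V$ is constant.

A trivialization $V_0\to c^*V$ has an adjoint $\varphi\colon c_!V_0\to V$, where $c_!$ takes the direct sum over the sheets. The map $\cL\rho\colon\cL S^2\to\cL\CP^\infty$ is an isomorphism on fundamental groups. Hence $c_!V_0\simeq(\cL\rho)^*V'$, where $V'$ is defined in the same way using the universal cover of $\cL\CP^\infty$. The system $V'$ is constant on the simply connected space $\CP^\infty\times\PP$. By Proposition \ref{prop:descent},
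$$\sD_{S^2}(c_!V_0)\simeq\sD_{\CP^\infty}(V')\simeq\sT(V')$$
is constant as well.

Over $\{*\}\times\PP$, the map $\varphi$ has a right inverse, given by any one sheet. So $\sD_{S^2}(\varphi)$ has a right inverse at the base point. Since the source of $\sD_{S^2}(\varphi)$ is constant, this right inverse extends to a map from a constant system into $\sD_{S^2}(c_!V_0)$. Its composite with $\sD_{S^2}(\varphi)$ is an equivalence.
\end{proof}

\subsection{Constancy on the constant loops}
\begin{theorem} \label{thm:constant}
Let $B$ be a simply connected finite CW-complex such that $\pi_2(B)$ has no $p$-torsion, and let $V$ be a local system of exponent $p^r$ on $\cL B$. Suppose that the pullback of $V$ to $S^2\times\PP$ is constant for every $\alpha\in p^r\pi_2(B)$. Then $\sT(V)$ is constant on $B$.
\end{theorem}

\begin{proof}
We have $\overline B\simeq BT\times K(A,2)$, where $T$ is a torus and $A$ is finite of order prime to $p$. Put $N=\sD_B(V)$. Since $V$ is constant on $\{*\}\times \PP$ and $\sT$ is additive, $N$ has exponent $p^r$.

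Regard $\alpha\in p^r\Hom(S^1,T)$ as an element of $p^r\pi_2(B)$. By Proposition \ref{prop:descent}, the pullback of $N$ along $B\alpha$ is $\sD_{S^2}((\cL\alpha)^*V)$, and this is constant by Proposition \ref{prop:sphere}. By Lemma \ref{lemma:torus}, $N$ is constant on $BT$. The map $KU[T]\to KU[T\times BA]$ is a $p$-local equivalence, so $N$ is constant on $\overline B$. Finally, $\sT(V)\simeq\rho^*N$.
\end{proof}

\section{Holomorphic curves and the splitting theorem}
In this section, we extend K-theory classes of the fiber over the universal family of chains. Theorem \ref{thm:constant} then allows us to push them down to $P$. For non-compact spaces, $K^0$ denotes representable K-theory.

\subsection{Global Kuranishi charts}
Let $(X,\Omega)$ be a symplectic manifold, not necessarily compact, with $[\Omega]$ integral. Let $J$ be a tame almost complex structure and let $A\in H_2(X;\ZZ)$ have area $d>0$. Let $\overline{\cM}$ be the moduli space of stable genus zero $J$-holomorphic maps in the class $A$ with two marked points.

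\begin{theorem} \label{thm:chart}
Let $\cM\subset\overline{\cM}$ be an open subset whose curves lie in a fixed compact subset of $X$. There is a compact Lie group $G$, a smooth $G$-manifold $\cT$ with finite stabilizers, a complex representation $E$, a continuous equivariant map $s\colon\cT\to E$ and continuous invariant maps $ev_1,ev_2\colon\cT\to X$, with the following properties.
\begin{enumerate}
\item There is a homeomorphism $s^{-1}(0)/G\cong\cM$ that identifies the maps $ev_i$ with the evaluation maps, and the stabilizers with the automorphism groups.
\item The bundle $T\cT/\gl$ has even rank and an equivariant stable complex structure.
\item Near a zero that represents a regular embedded sphere, there is a topological chart $\RR^c\times E$ in which $s$ is homotopic to the projection, through maps with zero set $\RR^c\times0$.
\end{enumerate}
\end{theorem}

For closed $X$ and $\cM=\overline{\cM}$, this is the chart of Abouzaid, McLean and Smith, see \cite[\S6]{AMS1}, \cite[\S4]{AMS2} and also \cite[\S2.1]{HS}. We go through their construction, quoting its local ingredients, in order to verify (3) and to see that closedness is needed only for Gromov compactness.

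\begin{proof}
Let $G=PU(d+1)$ and $G_\CC=PGL_{d+1}(\CC)$. The two-pointed stable genus zero maps of degree $d$ to $\CP^d$ whose image lies in no hyperplane form a smooth quasi-projective $G_\CC$-variety $\mathcal{F}$, with a universal curve $\Sigma$. A \emph{framed curve} is a point $\phi\in\mathcal{F}$ together with a map $v\colon\Sigma_\phi\to X$ in the class $A$, whose area on each component is the degree of $\phi$ on that component. Let $\mathcal{R}$ be the space of $J$-holomorphic framed curves. Then $\mathcal{R}/G_\CC\cong\overline{\cM}$, and the stabilizers are the automorphism groups. The $L^2$ Gram matrix of the homogeneous coordinates defines a continuous $G_\CC$-map
$$h\colon\mathcal{R}\to G_\CC/G\cong i\gl.$$
These assertions concern one curve and the curves near it, so compactness of $X$ plays no role in them. It follows that $\mathcal{R}\cong h^{-1}(0)\times i\gl$, with $h$ the projection, and that $h^{-1}(0)/G\cong\overline{\cM}$.

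By Gromov compactness, the closure of $\cM$ is compact. So is its preimage $Q$ in $h^{-1}(0)$. Consider compactly supported smooth sections of $\Omega^{0,1}_{\Sigma/\mathcal{F}}\boxtimes TX$ over $\Sigma\times X$, with support away from the nodes. For a given framed curve, finitely many of them span the cokernel of the linearized Cauchy--Riemann operator. By the Peter--Weyl theorem, they can be chosen inside a finite dimensional representation of $G$. Surjectivity is an open condition and $Q$ is compact, so a single finite dimensional complex representation $W$ of such sections suffices on $Q$.

Let $\cT_0$ be the space of triples $(\phi,v,w)$, where $(\phi,v)$ is a framed curve and $w\in W$, such that
$$\overline\partial_Jv+w|_{\operatorname{graph}(v)}=0$$
and the linearization in $(v,w)$ is surjective. The gluing theorem, which is again local, says that $\cT_0$ is a locally linear topological $G$-manifold and that $\cT_0\to\mathcal{F}$ is a fiberwise smooth submersion \cite{AMS1,Swaminathan}. The vertical tangent bundle is the kernel of the linearization. Deforming the linearization to its complex linear part makes this bundle stably complex.

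Replace $\cT_0$ by an invariant open neighborhood of the preimage of $\cM$ in $Q$, on which the stabilizers are finite and of finitely many types, and in which every point with $w=0$ lies over $\cM$. Extend $h$ equivariantly from $\{w=0\}$ to $\cT_0$ by Tietze's theorem and averaging. The tangent microbundle of $\cT_0$ lifts to the sum of $T\mathcal{F}$ and the vertical tangent bundle. By Lashof's theorem \cite{Lashof}, as applied in \cite{AMS1}, $\cT_0\times W'$ has a compatible equivariant smooth structure for some complex representation $W'$. Put
$$\cT=\cT_0\times\gl\times W',\qquad E=W\oplus(i\gl\oplus\gl)\oplus W',\qquad s=(w,h)\times\mathrm{id}.$$
Then (1) and (2) hold.

At a regular sphere, $w\colon\cT_0\to W$ has surjective derivative along the fibers over $\mathcal{F}$. By the inverse function theorem with parameters, $\cT_0$ is locally $\mathcal{R}\times W$, with $w$ the projection. If the sphere is embedded, then $h^{-1}(0)$ is locally a principal $G$-bundle over a manifold. The maps $(x,w)\mapsto(w,h(x,\lambda w))$, for $0\le\lambda\le1$, all have the same zero set, and for $\lambda=0$ we get the projection onto $W\times i\gl$. This proves (3).
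\end{proof}

We will also use the Gysin map for orbifolds. Let $\cT$ be a $G$-manifold with finite stabilizers that satisfies (2). Let $g\colon\cT\to X'$ be an invariant map to an almost complex manifold, and suppose that $g$ is proper on a closed invariant subset $\cZ$. Then there is a homomorphism
$$g_!\colon K_G^0(\cT,\cT\setminus\cZ)\to K^0(X').$$
It is the cap product with the Dirac class of the orbifold $\cT/G$, followed by pushforward in locally finite K-homology and Poincar\'e duality on $X'$. See \cite{Atiyah,Kasparov}, and \cite{AMS2} for its use with global charts. It depends only on a neighborhood of $\cZ$, it commutes with restriction to open subsets of $X'$, and for a free action it is the usual Gysin map of the manifold $\cT/G$.

\subsection{Transport along a family of spheres}
The following is a family version of the Seidel-type correspondences used in \cite{LMP,McDuff,AMS1}.

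\begin{proposition} \label{prop:transport}
Let $\cC\to U$ be a proper holomorphic map of K\"ahler manifolds with a holomorphic section $\sigma$, and suppose that it is a $\CP^1$-bundle near $z_0\in U$. Let $P\to\cC$ be a Hamiltonian fibration with fiber $M$ that is trivial over $\sigma(U)$ and over the fiber $\cC_{z_0}$. For every relatively compact open neighborhood $U'$ of $z_0$, the restriction map
$$K^0(P|_{U'})\to K^0(M),$$
to the fiber over any point of $\cC_{z_0}$, is surjective.
\end{proposition}

Here $P|_{U'}$ is the preimage of $U'$ under the projection $q\colon P\to U$.

\begin{proof}
We may assume that $P$ is smooth, cf.~\cite[\S2.1]{LM}. Over a small ball $O\subset U'$ around $z_0$, choose identifications
$$\cC|_O=O\times\CP^1,\qquad P|_O=O\times\CP^1\times M,$$
in which $\sigma$ is the section $\infty$. After shrinking $O$, there is a Hamiltonian connection on $P$ that is trivial over $O$. Its coupling form $\tau$ is a closed extension of the fiberwise symplectic form $\omega$, and it equals $\omega$ over $O$.

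Let $J$ be the lift of the complex structure of $\cC$ on the horizontal spaces, and let it be $\omega$-compatible on the vertical spaces. We take $J$ to be a product over $O$. Choose a relatively compact open set $U''$ containing the closure of $U'$, and put $X=P|_{U''}$ and $X'=P|_{U'}$. Adding a large multiple of the K\"ahler form of $\cC$ to $\tau$ gives a symplectic form that tames $J$ on a compact manifold with boundary containing $X$. After a small perturbation and rescaling, we obtain an integral symplectic form on $X$ that tames $J$.

Let $A$ be the class of $\{z_0\}\times\CP^1\times\{m\}$. The map $q$ is holomorphic and $q_*A=0$, so every stable map in the class $A$ lies in a fiber of $q$. Let $\cM$ be the open set of two-pointed stable maps that lie over $U'$. By Gromov compactness, $ev_1\colon\cM\to X'$ is proper. Choose a chart as in Theorem \ref{thm:chart}, shrunk so that $ev_1(\cT)\subset X'$. Let $\cZ=s^{-1}(0)$ and let $\lambda(s)\in K_G^0(\cT,\cT\setminus\cZ)$ be the pullback of the Thom class of $E$.

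Let $a\in K^0(M)$. Since $P$ is trivial over $\sigma(U)$, the class $a$ extends to a class $a'$ on $\sigma^*P$. The inclusion $\iota\colon\sigma^*P\to P$ is a closed embedding whose normal bundle is a complex line bundle. Define
$$\Phi(a)=(ev_1)_!\big(\lambda(s)\cdot ev_2^*\iota_!a'\big)\in K^0(X').$$

We compute $\Phi(a)$ over $O$. Consider a stable map in the class $A$ with image in $\{z\}\times\CP^1\times M$. Integrating the K\"ahler form of $\cC$ shows that its projection to $\CP^1$ has degree one. Integrating $\tau$ shows that its projection to $M$ has area zero, and so is constant. Thus, the part of $\cM$ over $O$ is
$$\cM_O=O\times\CP^1\times\CP^1\times M,$$
where the two spheres record the marked points. These curves have no automorphisms, so $G$ acts freely near their preimage in $\cT$. Those with distinct marked points are embedded spheres. They are regular, because the pullback of $TX$ is the sum of $T\CP^1$ and a trivial bundle, with the standard Cauchy--Riemann operator.

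By duality in the manifold part of $\cT/G$, the class $\lambda(s)$ corresponds to a class in the locally finite K-homology of $\cM_O$. We write this class as $\nu\cap[\cM_O]$ with $\nu\in K^0(\cM_O)$. By Theorem \ref{thm:chart}(3), it is a local generator at some point. Hence $\nu$ has rank $\pm1$ and is a unit. On $\cM_O$, the map $ev_1$ forgets the second sphere, and $ev_2^*\iota_!a'$ is the product of $a$ with the class of the point $\infty$ in the second sphere. It follows that
$$\Phi(a)|_M=\nu|_M\cdot a.$$
Since the unit $\nu|_M$ does not depend on $a$, every class on $M$ is of this form.
\end{proof}

\begin{corollary} \label{cor:universal class}
Let $P\to B$ be a Hamiltonian fibration over a simply connected finite CW-complex. For every $a\in K^0(M)$, there is a class
$$\widetilde a\in K^0(Y^c\times_BP;\ZZ_p)$$
whose pullback along $e\times1\colon\PP\times M\to Y^c\times_BP$ is $1\times a$.
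\end{corollary}

\begin{proof}
Let $Z\subset Y^c$ be a finite simplicial subset that contains $y_0$, and choose $f\colon\cC\to B$ as in Lemma \ref{lemma:thicken}. Apply Proposition \ref{prop:transport} to $f^*P$, with $\sigma=\sigma_\infty$, $z_0=y_0$ and $U'\supset|Z|$, and then restrict along $\sigma_0$. This shows that $K^0(Z\times_BP)\to K^0(M)$ is surjective.

The extensions of $a$ to $K^0(Z\times_BP;\ZZ_p)$ therefore form a non-empty compact set. Since $p$-adic K-theory is the inverse limit of its values on finite subcomplexes, $a$ extends to $Y^c\times_BP$. Finally, the map
$$(e\times1)^*\colon K^0(Y^c\times_BP;\ZZ_p)\to K^0(M;\ZZ_p)[[u]]$$
is linear over $K^0(\PP;\ZZ_p)=\ZZ_p[[u]]$, which acts on the source through $\ell_0$. We have shown that it is surjective modulo $u$. It is surjective by Nakayama's lemma.
\end{proof}

\subsection{The splitting theorem}
\begin{proof}[Proof of Theorem \ref{thm:local}]
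Attach finitely many $2$-cells to $B$ so as to kill the fundamental group. The fibration extends over them, and $H_2(B;\ZZ)$ changes by a free summand. We may thus assume that $B$ is simply connected and that $\pi_2(B)$ has no $p$-torsion.

Let $a\in K^0(M)$ and $r\ge1$, and let $V$ be the local system of Proposition \ref{prop:nodes}. The section $e$ defines a map $KU\to V$ over $\{*\}\times\PP$. The class $\widetilde a$ of Corollary \ref{cor:universal class}, reduced modulo $p^r$, defines a map of local systems over $P\times\PP$,
$$\widetilde a\colon(\pi\times1)^*(V|_{B\times\PP})\to KU/p^r.$$
Over $M\times\PP$, the composite $KU\to V\to KU/p^r$ is pulled back from the class $a$ on $M$.

Now apply $\sT$. By Proposition \ref{prop:nodes} and Theorem \ref{thm:constant}, the local system $\sT(V)$ is constant. Hence the element $\sT(e)(1)$ of its fiber at the base point extends to a section $\sigma$ over $B$. We obtain a class
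$$\sT(\widetilde a)(\pi^*\sigma)\in\sT(KU/p^r)^0(P).$$
Its restriction to $M$ is the image of $a\in K^0(M;\ZZ/p^r)=(ku/p^r)^0(M)$ under the natural map
$$ku/p^r\to\sT(KU/p^r)\simeq\sT(KU)/p^r.$$

Map this class further to $(\WW/p^r)^0(P)$, where $\WW$ is as in Lemma \ref{lemma:faithful}. By flatness, we have $(\WW/p^r)^0(S)\cong K^0(S;\ZZ/p^r)\otimes\pi_0\WW$ for finite complexes $S$. Hence $a\otimes1$ is in the image of
$$K^0(P;\ZZ/p^r)\otimes\pi_0\WW\to K^0(M;\ZZ/p^r)\otimes\pi_0\WW.$$
By faithful flatness, the reduction of $a$ extends to $K^0(P;\ZZ/p^r)$. These groups are finite, so we may pass to the limit over $r$ and conclude that $a$ extends to $K^0(P)\otimes\ZZ_p$. Thus, the finitely generated cokernel of $K^0(P)\to K^0(M)$ vanishes after tensoring with $\ZZ_p$, and hence after localizing at $p$.
\end{proof}

\end{document}
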